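\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sm}{\setminus}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\kerv}{\operatorname{kerv}}

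\begin{document}
\title[Gluck twists, $s$-cobordisms, and exotic orientable 4-manifolds]{Gluck twists on homotopic spheres:\\ $s$-cobordisms and exotic orientable 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K40, 57R55, 57R67, 57R80}
\keywords{Gluck twist, $s$-cobordism, Rochlin invariant}

\begin{abstract}
Let $S$ and $T$ be homotopic 2-spheres with trivial normal bundles in a compact 4-manifold $M$. We prove that the Gluck twists $M_S$ and $M_T$ are topologically $s$-cobordant whenever $\pi_1(M)$ has no element of order two. They are therefore homeomorphic if $\pi_1(M)$ is also good. We then show that the smooth analogue is false. There is a closed, orientable, smooth 4-manifold $M$ containing homotopic smooth spheres $S$ and $T$ such that $M_T$ is diffeomorphic to $M$, while $M_S$ is homeomorphic to $M$ but not even smoothly $h$-cobordant to it. This answers two questions of Kasprowski, Powell, and Ray. The obstruction comes from Rochlin's theorem and uses no gauge theory.
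\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a 2-sphere with trivial normal bundle in the interior of a compact 4-manifold $M$. For $u\in S^1\subseteq\CC$, let $r_u$ be the rotation of $S^2$ about its poles through the angle $\arg u$, and define
\[G\colon S^1\times S^2\to S^1\times S^2,\qquad G(u,y)=(u,r_u(y)).\]
Cutting out a tubular neighbourhood $D^2\times S^2$ of $S$ and regluing it by $G$ produces the \emph{Gluck twist}~$M_S$ \cite{Glu62}. It has the same boundary and fundamental group as $M$. The operation makes sense for smooth spheres in smooth manifolds and for locally flat spheres in topological manifolds.

Kasprowski, Powell, and Ray \cite{KPR23} studied how $M_S$ depends on $S$. They proved that concordant spheres have $s$-cobordant Gluck twists, and that homotopic spheres have simple homotopy equivalent Gluck twists. Our first result obtains the stronger conclusion from the weaker hypothesis, provided that the fundamental group has no 2-torsion.

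\begin{theorem}\label{thm:top}
Let $M$ be a compact $4$-manifold such that $\pi_1(M)$ has no element of order two. Let $S,T\subseteq M$ be homotopic, locally flat $2$-spheres with trivial normal bundles. Then $M_S$ and $M_T$ are topologically $s$-cobordant rel.\ boundary.
\end{theorem}

The proof is in Sections~\ref{sec:local} and~\ref{sec:top}. Its main step confines the homotopy to a codimension zero submanifold with free fundamental group, so that no information about the $L$-theory of $\pi_1(M)$ is needed. The $s$-cobordism theorem \cite[Theorem~7.1A]{FQ90} gives the following consequence.

\begin{corollary}\label{cor:homeo}
In the situation of Theorem~\ref{thm:top}, if $\pi_1(M)$ is good then $M_S$ and $M_T$ are homeomorphic rel.\ boundary.
\end{corollary}

This covers all groups of odd order and all torsion-free solvable groups, with no condition on the orientability or the boundary of $M$. By comparison, \cite[Corollary~1.3]{KPR23} applies to closed orientable manifolds with cyclic fundamental group (including even order, which we do not treat), and to good groups subject to two conditions on assembly maps and one on $H_3(-;\Z/2)$. The last of these already fails for closed manifolds with fundamental group $\Z^3$. The hypothesis in Theorem~\ref{thm:top} cannot be dropped, since \cite[Proposition~5.1]{KPR23} gives a counterexample with the good fundamental group $\Z/2*\Z/2$.

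Gluck twists are blow-downs of $M\#\CP^2$. So Theorem~\ref{thm:top} is related to the work of Freedman--Quinn \cite[Chapter~10]{FQ90} and Stong \cite{Sto93,Sto94} on the uniqueness of connected sum decompositions, where elements of order two play the same r\^ole. We claim no novelty for the cases that follow from their results. Their method compares the spheres that are blown down, and meets a secondary obstruction in a quotient of $H_1(M;\Z/2)$. Our proof does not meet this obstruction, and the examples below show that the difference matters.

\subsection{Effect on the smooth structure}

Following Stong, call $S$ \emph{$s$-characteristic} if $S\cdot x\equiv x\cdot x \pmod 2$ for all $x\in\pi_2(M)$. The next statement is proved in Section~\ref{sec:smooth}. Case~(ii) is a direct application of the Freedman--Quinn--Stong concordance theorem, in the form given by Klug and Miller \cite{KM22}.

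\begin{theorem}\label{thm:smooth}
In the situation of Theorem~\ref{thm:top}, let $M$ be smooth and orientable, and let $S$ and $T$ be smooth. Suppose that either
\begin{enumerate}[(i)]
\item $H_1(M;\Z/2)=0$, or
\item $S$ is not $s$-characteristic.
\end{enumerate}
Then $M_S$ and $M_T$ are smoothly $s$-cobordant rel.\ boundary.
\end{theorem}

Akbulut \cite{Akb88} found a Gluck twist that changes the smooth structure of a nonorientable 4-manifold. Further nonorientable examples appear in \cite{Tor17,BT25}, and \cite[Proposition~1.6]{KPR23} gives one arising from homotopic spheres. Whether two Gluck twists on an \emph{orientable} 4-manifold can form an exotic pair is \cite[Question~1.7]{KPR23}. We show that they can, even when the manifold is closed and the spheres are homotopic.

\begin{theorem}\label{thm:exotic}
Let $p\geq5$ be odd, and let $M$ be the principal circle bundle over $(S^2\times S^1)\#(S^2\times S^1)$ whose Euler class is $p$ times a primitive class. Then $M$ contains homotopic smooth $2$-spheres $S$ and $T$, with trivial normal bundles, such that
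\begin{enumerate}[(i)]
\item $M_T$ is diffeomorphic to $M$;
\item $M_S$ is homeomorphic to $M$;
\item $M_S$ is not smoothly $h$-cobordant to $M$.
\end{enumerate}
In particular, the single Gluck twist along $S$ changes the smooth structure of $M$.
\end{theorem}

We construct the spheres in Sections~\ref{sec:knot} and~\ref{sec:exotic}. The manifold $M$ is closed and spin, and $\pi_1(M)\cong\Z/p\times F_2$ with $F_2$ free of rank two. So Theorem~\ref{thm:smooth} is false without its alternatives (i) and~(ii). Theorem~\ref{thm:exotic} also answers \cite[Question~1.17]{KPR22}, which asks for smooth, orientable 4-manifolds that are topologically but not smoothly $h$-cobordant. This cannot happen for manifolds with an $S^2\times S^2$ summand, by Galvin's realisation of the Casson--Sullivan invariant; see \cite{Gal24} and \cite[Lemma~2.4]{KP26}. Table~\ref{table} compares the examples.

\begin{table}[ht]
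\begin{tabular}{@{}lcccc@{}}
\toprule
& $S$, $T$ homotopic & $M$ orientable & $M_S\cong_{\mathrm{Top}}M_T$ & $M_S\cong_{\mathrm{Diff}}M_T$\\
\midrule
\cite{Akb88} & no & no & yes & no\\
\cite[Proposition~1.4]{KPR23} & yes & yes & no & no\\
\cite[Proposition~1.6]{KPR23} & yes & no & yes & no\\
Theorem~\ref{thm:exotic} & yes & yes & yes & no\\
\bottomrule
\end{tabular}
\medskip
\caption{Pairs of Gluck twists on closed 4-manifolds.}\label{table}
\end{table}

The manifold $M_S$ is obtained from $M$ by Fintushel--Stern knot surgery \cite{FS98}. The construction is modelled on Scharlemann's manifolds \cite{Sch76} and Akbulut's fake fishtail \cite{Akb99}. To distinguish $M_S$ from $M$ we compare the Rochlin invariant of a hypersurface with its $\rho$-invariants. This idea goes back to the nonorientable examples of Cappell--Shaneson \cite{CS76} and Fintushel--Stern \cite{FS81}. In an orientable manifold one usually cannot control the signature of the region between two hypersurfaces. We gain that control from the acyclicity of $M$ with twisted coefficients, in the spirit of Weinberger's higher $\rho$-invariants \cite{Wei99}.

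Our obstruction needs $H^1(M;\Z)\neq0$, so the following case is left open here.

\begin{question}
Can two Gluck twists on an orientable $4$-manifold with finite fundamental group be homeomorphic but not diffeomorphic?
\end{question}

\subsection{Conventions}
Manifolds of dimension four are connected unless they arise as transverse preimages. We write $I=[0,1]$, and $\nu(-)$ for a closed tubular neighbourhood. The Kirby--Siebenmann invariant is denoted $\ks$. From Section~\ref{sec:smooth} onwards, manifolds and embeddings are smooth unless we say otherwise. Results in \cite{KPR22,KPR23} are numbered as in the arXiv versions.

\subsection*{Outline}
Section~\ref{sec:local} localises the homotopy, and Section~\ref{sec:top} deduces Theorem~\ref{thm:top}. Section~\ref{sec:smooth} proves Theorem~\ref{thm:smooth}. In Section~\ref{sec:knot} we use knot surgery to modify a sphere within its homotopy class, and in Section~\ref{sec:exotic} we prove Theorem~\ref{thm:exotic}.

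\section{Localising the homotopy}\label{sec:local}

The goal of this section is the following proposition, which is the only step in the proof of Theorem~\ref{thm:top} that uses the hypothesis on $\pi_1(M)$. We use normal bundles, transversality, and generic immersions in the topological category as in \cite[Chapters~1, 8, and~9]{FQ90}.

\begin{proposition}\label{prop:local}
Let $M$, $S$, and $T$ be as in Theorem~\ref{thm:top}. After isotopies of $S$ and of $T$, there is a compact, connected, codimension zero submanifold $U\subseteq\Int M$ such that $\pi_1(U)$ is free, $S\cup T\subseteq\Int U$, and $S$ and $T$ are homotopic in $U$.
\end{proposition}

\begin{proof}
The spheres are homotopic and have equal normal Euler numbers, so they are related by isotopies, finger moves, and Whitney moves; see \cite[Section~1.6]{FQ90} and \cite[Theorem~1.2]{PRT25}. A finger move is guided by an arc, a Whitney move is the inverse of a finger move, and arcs in a 4-manifold are generically disjoint. So we may perform all the finger moves first.

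This gives a generically immersed sphere $\Sigma$ and two collections $\mathcal V$ and $\mathcal W$ of Whitney discs for $\Sigma$. Each collection pairs all the double points, and consists of pairwise disjoint, framed, embedded discs with interiors disjoint from $\Sigma$. Up to isotopy, the Whitney moves along $\mathcal V$ yield $S$ and those along $\mathcal W$ yield $T$. The two collections may intersect each other.

Let $\nu\Sigma$ be a plumbed neighbourhood of $\Sigma$, and let $E=M\sm\Int\nu\Sigma$. We may move $\mathcal W$ by ambient isotopies fixing $\Sigma$, since these do not change the isotopy class of $T$. By uniqueness of normal bundles, we can therefore assume that every disc in either collection meets $\nu\Sigma$ in a collar of its boundary and meets $E$ in a properly embedded disc. We can also assume that these truncated discs have disjoint boundaries in the 3-manifold $\partial\nu\Sigma$ and transverse interiors.

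Order the two sheets at each double point $q$. Let $x_q$ be a based loop that runs along $\Sigma$ to $q$, arrives on the first sheet, and returns on the second, changing sheets nowhere else. The $x_q$ freely generate $\pi_1(\nu\Sigma)$. Since $S^2$ is simply connected, a Whitney circle pairing $q$ with $q'$ is conjugate to a word $x_q^{\pm1}x_{q'}^{\pm1}$. Let $\Gamma$ be the quotient of $\pi_1(\nu\Sigma)$ by the Whitney circles of both collections.

Consider the graph with a vertex for each double point and an edge for each Whitney disc. Every vertex meets one edge from $\mathcal V$ and one from $\mathcal W$, so the graph is a disjoint union of cycles. Eliminating generators around a cycle leaves one generator $x$, and one relator which is either trivial or $x^{\pm2}$. Hence $\Gamma$ is a free product of copies of $\Z$ and $\Z/2$. Let $y_1,\dots,y_m$ generate the $\Z/2$ factors. The map $\pi_1(\nu\Sigma)\to\pi_1(M)$ factors through $\Gamma$, and $\pi_1(M)$ has no element of order two. So each $y_j$ is null-homotopic in $M$.

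Represent the $y_j$ by disjoint simple closed curves $c_j\subseteq\partial\nu\Sigma$ that miss the truncated discs. Choose a null-homotopy of $c_j$ that starts by moving into $E$ and is transverse to $\Sigma$. We may assume that it meets $\nu\Sigma$ only in $c_j$ and in normal discs. Its part in $E$ is then a planar surface $D_j$, bounded by $c_j$ and some meridians of $\Sigma$. Put the $D_j$ in general position. Together with the truncated Whitney discs they form a generic proper immersion of a compact surface in $E$, with embedded boundary. Define $U$ to be the union of $\nu\Sigma$ and a plumbed neighbourhood of this immersion.

The meridians in $\partial D_j$ bound normal discs in $\nu\Sigma$. So up to homotopy equivalence, $U$ is obtained from $\nu\Sigma$ in two steps. First attach 2-cells along the Whitney circles and the $c_j$. Then identify finitely many pairs of points, one for each double point in $E$ and one for each of the meridians. Each identification adds a free factor $\Z$ to the fundamental group. Therefore
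\[\pi_1(U)\cong\big(\Gamma/\langle\!\langle y_1,\dots,y_m\rangle\!\rangle\big)*\Z*\dots*\Z,\]
which is free.

Finally, $U$ is a neighbourhood of $\Sigma$ and all the Whitney discs, so both sets of Whitney moves can be carried out in $\Int U$. The resulting spheres are isotopic in $M$ to $S$ and $T$, and both are homotopic to $\Sigma$ in $U$.
\end{proof}

\section{\texorpdfstring{Topological $s$-cobordism}{Topological s-cobordism}}\label{sec:top}

Here we prove Theorem~\ref{thm:top}. We need one fact about free fundamental groups, which is known to experts. Its proof is that of \cite[Corollary~1.3\,(ii)]{KPR23}, with the last step taken from the proof of \cite[Theorem~12.6]{HKPR25}. We include it to show that boundary and nonorientability are allowed, and that the disc embedding theorem for free groups is not used.

\begin{lemma}\label{lem:free}
Let $f\colon X'\to X$ be a homotopy equivalence of compact topological $4$-manifolds that restricts to a homeomorphism of the boundaries. Suppose that $F=\pi_1(X)$ is free and that $\ks(X')=\ks(X)$. Then $X'$ and $X$ are $s$-cobordant rel.\ boundary.
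\end{lemma}

\begin{proof}
Let $w$ be the orientation character and let $c\colon X\to BF$ be a classifying map. For $r=4,5$, the set of normal invariants $\cN(X\times I^{r-4},\partial)$ is identified with $H_r(X;\LL\langle1\rangle^w)$. The surgery obstruction $\sigma_r$ is then the composite
\[H_r(X;\LL\langle1\rangle^w)\xrightarrow{c_*}H_r(F;\LL\langle1\rangle^w)\xrightarrow{A_r}L_r(\Z F,w),\]
where $A_r$ is the assembly map \cite{Ran92}. For free groups, $A_4$ is injective and $A_5$ is surjective; see \cite{Cap73} and \cite[Remark~4.1\,(c)]{KPR23}. Since $BF$ is a wedge of circles, $c$ has a right homotopy inverse. Hence $\sigma_5$ is surjective.

There is an exact sequence
\[H_0(X;\Z^w)\to H_4(X;\LL\langle1\rangle^w)\xrightarrow{\kerv}H_2(X;\Z/2),\]
in which $\kerv$ is the Poincar\'e dual of the Kervaire class. The map $c_*$ carries $H_0(X;\Z^w)$ isomorphically onto $H_4(F;\LL\langle1\rangle^w)=H_0(F;\Z^w)$. So $\sigma_4$ is injective on the kernel of $\kerv$. Write $\kerv(f)$ for the value of $\kerv$ on the normal invariant of $f$. Since $H_1(X;\Z)$ is torsion-free and $H_2(F;\Z)=0$, this class is represented by some $\alpha\in\pi_2(X)$.

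\begin{claim}\label{claim}
If $w_2(\alpha)=0$, then $X'$ and $X$ are $s$-cobordant rel.\ boundary. This does not require the hypothesis on $\ks$.
\end{claim}

Let $g\colon X\to X$ be the Novikov pinch map associated with $\alpha$. It is a homotopy equivalence, it is the identity on $\partial X$ and on homology, and $\kerv(g)=[\alpha]$ because $w_2(\alpha)=0$; see \cite[Theorem~5.1]{CH90} and \cite[Theorem~18]{KT01}. By the composition formula for normal invariants, $\kerv(g\circ f)=0$. The surgery obstruction of a homotopy equivalence vanishes, so $g\circ f$ has trivial normal invariant. Choose a normal bordism rel.\ boundary from $g\circ f$ to $\Id_X$. As $\sigma_5$ is surjective, we can arrange that its surgery obstruction is zero by stacking on it a normal bordism from $\Id_X$ to itself. Surgery in dimension five turns it into an $h$-cobordism. This is an $s$-cobordism since $\operatorname{Wh}(F)=0$, and the claim follows.

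It remains to rule out $w_2(\alpha)=1$. Let $e\colon{*\CP^2}\to\CP^2$ be a homotopy equivalence from the Chern manifold, which has $\ks=1$. Since $\ks$ is a cobordism invariant, Claim~\ref{claim} shows that $\kerv(e)\neq0$, so $\kerv(e)=[\CP^1]$. If $w_2(\alpha)=1$, then
\[f\#e\colon X'\#{*\CP^2}\to X\#\CP^2\]
has $\kerv(f\#e)=[\alpha]+[\CP^1]$, and $w_2$ vanishes on this class. Claim~\ref{claim} then gives $\ks(X')+1=\ks(X)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Isotopic spheres have homeomorphic Gluck twists, so we may assume that there is a submanifold $U$ as in Proposition~\ref{prop:local}. By \cite[Theorem~1.2]{KPR23}, Gluck twists along homotopic spheres in a compact 4-manifold are simple homotopy equivalent by a map that is the identity on the boundary. Applied to $U$, this gives such a map $U_T\to U_S$. The group $\pi_1(U_S)\cong\pi_1(U)$ is free, and $\ks(U_S)=\ks(U)=\ks(U_T)$ by additivity; see \cite[Lemma~2.1 and (4.1)]{KPR23}. Lemma~\ref{lem:free} provides an $s$-cobordism $W_U$ rel.\ boundary between $U_S$ and $U_T$. Set
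\[W=W_U\cup_{\partial U\times I}\big((M\sm\Int U)\times I\big).\]
By the gluing theorem for simple homotopy equivalences, the inclusions of $M_S$ and $M_T$ in $W$ are simple homotopy equivalences.
\end{proof}

\section{\texorpdfstring{Smooth $s$-cobordism}{Smooth s-cobordism}}\label{sec:smooth}

This section contains the proof of Theorem~\ref{thm:smooth}. We use the following case of \cite[Theorem~1.1]{KM22}. Let $A_0$ and $A_1$ be homotopic, oriented, embedded spheres in an orientable 4-manifold whose fundamental group has no element of order two, so that the Freedman--Quinn invariant vanishes. If $A_0$ is not $s$-characteristic, and meets some immersed sphere transversely in a single point, then $A_0$ and $A_1$ are smoothly concordant.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
In case (i), let $W$ be the topological $s$-cobordism from Theorem~\ref{thm:top}. The only obstruction to extending the smooth structure of $\partial W$ over $W$ lies in $H^4(W,\partial W;\Z/2)\cong H_1(M;\Z/2)=0$ \cite[Essay~IV]{KS77}.

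In case (ii), let $N=M\#\CP^2$, $A_0=S\#\CP^1$, and $A_1=T\#\CP^1$, with the tubes chosen so that $A_0$ and $A_1$ are homotopic. Blowing down $A_0$ and $A_1$ gives $M_S$ and $M_T$ respectively. This is \cite[Lemma~3.1]{KPR23}, whose proof yields a diffeomorphism when the data are smooth. A parallel copy of $\CP^1$ meets $A_0$ once, and $A_0$ is not $s$-characteristic because $S$ is not. So there is a smooth concordance $C\subseteq N\times I$ from $A_0$ to $A_1$.

The sphere bundle of $\nu C$ is $S^3\times I$. Replacing $\nu C$ by $D^4\times I$ gives a cobordism $W$ from $M_S$ to $M_T$. The pieces exchanged and their common boundary are simply connected, so both ends of $W$ include by isomorphisms on fundamental groups. The pieces are also products. By excision, the relative chain complexes of $W$ with respect to its ends are therefore simple homotopy equivalent to those of $N\times I$. Thus $W$ is an $s$-cobordism.
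\end{proof}

\section{Homotopic spheres from knot surgery}\label{sec:knot}

We now describe a way to change a sphere without changing its homotopy class. Let $K\subseteq S^3$ be a knot with exterior $E_K$, and let $\eta$ be a framed knot in a 3-manifold $Y$. Define $Y(K)$ by replacing $\nu\eta$ with $E_K$, gluing the meridian of $K$ to the framing curve of $\eta$ and the longitude of $K$ to the meridian of $\eta$. Write $S^1_t=\R/2\pi\Z$. If a 4-manifold $X$ contains $\nu\eta\times S^1_t$, the \emph{knot surgery} $X(K)$ is obtained by replacing it with $E_K\times S^1_t$.

We use the following model. Write $D^2=\Delta\cup A$, where $\Delta$ is a smaller concentric disc and $A$ is the annulus around it. Set $D^3=D^2\times I$ and $N=\Delta\times I$. Let $\eta$ be the core of the solid torus $A\times I$, with its 0-framing in $D^3$, and take $\nu\eta\subseteq\Int(A\times I)$. For a small $\varepsilon>0$ define
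\begin{equation}\label{eq:P}
P=(A\times I\times S^1_t)\cup(N\times[-2\varepsilon,2\varepsilon])\subseteq D^3\times S^1_t.
\end{equation}
Let $J=[2\varepsilon,2\pi-2\varepsilon]$ and $J'=[\varepsilon,2\pi-\varepsilon]$. Then $P$ is the result of removing the thickened arc $N\times J$ from $D^3\times S^1_t$. The part $Q=P\cap(D^3\times J')$ is the exterior of an unknotted arc in a 4-ball, so $Q\cong S^2\times D^2$. If $\gamma$ is a radial arc of $A$, then $C=\gamma\times I\times\{\pi\}$ is a fibre $\{\mathrm{pt}\}\times D^2$ of $Q$, and $\partial C\subseteq\partial P$. The rest of $P$ is the 1-handle $D^3\times[-\varepsilon,\varepsilon]$.

\begin{lemma}\label{lem:knot}
Let $P$ be embedded in the interior of a $4$-manifold $X$, and let $K$ be any knot. There is a diffeomorphism $g\colon X(K)\to X$ that is the identity outside $P$ and has the following property. If $T\subseteq X\sm(\nu\eta\times S^1_t)$ is a $2$-sphere, regarded also as a sphere in $X(K)$, then $g(T)$ is homotopic to $T$ in $X$.
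\end{lemma}

\begin{proof}
The exterior of $\eta$ in $D^3$ is a punctured solid torus, in which the framing curve of $\eta$ bounds a disc. So $D^3(K)$ is the punctured meridional filling of $E_K$, which is a ball. Choose a diffeomorphism $\theta\colon D^3(K)\to D^3$ that is the identity near the boundary.

The image $\theta(N)$ is a tube around a knotted arc, and we assert that it carries the 0-framing. The product of a radius of $D^2$ with $I$ is a disc that spans the core of $N$, induces its product framing, and meets $\nu\eta$ in one meridian disc. Replacing that meridian disc with a Seifert surface for $K$ gives a spanning surface in $D^3(K)$ that induces the same framing. This proves the assertion.

In the 4-ball $D^3\times J'$, crossing changes of the arc can be realised by isotopies. Each of them alters the framing by $\pm2$, which is trivial in $\pi_1(SO(3))$. So the embedding $\theta\times\Id\colon N\times J\to D^3\times J'$ is isotopic, rel.\ its ends, to the inclusion. By isotopy extension there is a diffeomorphism $\Phi$ of $D^3\times S^1_t$, supported in the interior of $D^3\times J'$, such that $\Phi\circ(\theta\times\Id)$ is the identity near $N\times J$. This composite restricts to a diffeomorphism $P(K)\to P$ that is the identity near the boundary. Extend it by the identity to obtain $g$.

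Next choose a degree one map $E_K\to\nu\eta$ that restricts to the gluing map on the boundary. Its product with $S^1_t$ extends by the identity to a map $f\colon X(K)\to X$ with $f(T)=T$. Let $h=f\circ g^{-1}$. Then $h$ is the identity outside $\Int P$, and $h(g(T))=T$. It therefore suffices to show that $h$ fixes every free homotopy class of maps $S^2\to X$.

By construction $h(Q)\subseteq Q$. Moreover $h$ is the identity on $\partial Q\cap\partial P$, and maps each of the two balls $D^3\times\partial J'$ to itself. So $h$ restricts to a degree one self-map of $(Q,\partial Q)$. The discs $h(C)$ and $C$ differ by $bx$, where $b\in\Z$ and $x$ generates $\pi_2(Q)\cong\Z$. Attach a 2-handle to $Q$ along $\partial C$ with the framing induced by $C$, and extend $h$ over it by the identity. This gives a degree one self-map of a punctured $S^2\times S^2$ preserving the boundary, and such a map induces an isometry of the intersection form. It sends the class $z$ of the capped-off disc $C$ to $z+bx$. Since $z\cdot z=x\cdot x=0$ and $z\cdot x=\pm1$, we get $b=0$.

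Thus $h|_C$ is homotopic rel.\ boundary to the inclusion. It follows that the restriction of $h$ to $(X\sm\Int P)\cup C$ is homotopic to the inclusion. Up to homotopy, $X$ is obtained from this subspace by attaching a 3-cell and a 4-cell. So every map $S^2\to X$ can be homotoped into the subspace, which completes the proof.
\end{proof}

\section{Exotic orientable manifolds from Gluck twists}\label{sec:exotic}

In this section we prove Theorem~\ref{thm:exotic}. Fix an odd integer $p\geq5$, and let $M\to B$ be the circle bundle in the statement. The image of the boundary map $\pi_2(B)\to\pi_1(S^1)$ is $p\Z$. So $\pi_1(M)$ is a central extension of $F_2$ by $\Z/p$, and hence is $\Z/p\times F_2$, with the fibre generating $\Z/p$. Since $B$ is parallelisable, so is $M$, and in particular $M$ is spin.

We recall two invariants of a closed, oriented 3-manifold $Y$. For a spin structure $s$, the \emph{Rochlin invariant} $\mu(Y,s)\in\Z/16$ is the signature of any compact, smooth, spin 4-manifold with spin boundary $(Y,s)$. For a character $\chi\colon H_1(Y)\to U(1)$ with finite image there is an invariant $\rho(Y,\chi)\in\mathbb Q$ \cite{APS75,CG78}. It is additive under disjoint union, and if $\chi$ is defined on a compact, oriented 4-manifold $V$ then
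\begin{equation}\label{eq:rho}
\rho(\partial V,\chi)=\sigma_\chi(V)-\sigma(V).
\end{equation}
Here $\sigma_\chi$ is the signature of the intersection form on $H_2(V;\CC_\chi)$. The invariant $\rho$ vanishes for the trivial character. Both $\mu$ and $\rho$ vanish on $S^1\times S^2$, since all spin structures and characters extend over $S^1\times D^3$.

Let $L$ be the circle bundle over $S^2$ with Euler number $pk\neq0$. Suppose that $\chi$ sends its fibre to $\zeta=e^{2\pi i/p}$. By \cite[Lemma~3.1]{CG78}, for $0<j<p$,
\begin{equation}\label{eq:lens}
\rho(L,\chi^j)=\pm\Big(\frac{2kj(p-j)}{p}-\sgn k\Big),
\end{equation}
where the overall sign depends only on orientations.

These invariants give an obstruction to being smoothly $h$-cobordant to $M$.

\begin{proposition}\label{prop:obstruction}
Let $Z$ be a closed $4$-manifold that is smoothly $h$-cobordant to $M$, and let $Y\subseteq Z$ be a closed, connected, oriented, nonseparating hypersurface. Suppose that $\rho(Y,\chi|_Y)=0$ for every character $\chi$ of $H_1(Z)$ with $\chi^p=1$. Then $\mu(Y,s|_Y)=0$ for every spin structure $s$ on $Z$.
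\end{proposition}

\begin{proof}
Let $W$ be the $h$-cobordism. Extend $s$ over $W$, and let $\varphi\in H^1(W;\Z)$ extend the primitive class dual to $Y$. The fibre of $M$ is torsion in homology, so $\varphi|_M$ is pulled back from a primitive class in $H^1(B;\Z)$. Every automorphism of $H^1(B;\Z)$ is induced by a diffeomorphism of $B$, so this class is dual to an embedded 2-sphere. The preimage $Y_0\subseteq M$ of that sphere is dual to $\varphi|_M$, and is a circle bundle over $S^2$ with Euler number $pk$ for some $k\in\Z$. Represent $\varphi$ by a smooth map $W\to S^1$ with a regular value whose preimage $V$ has boundary $Y\sqcup-Y_0$. The manifold $V$ inherits a spin structure from $W$.

Choose a character $\chi$ of $H_1(W)\cong H_1(M)$ with $\chi^p=1$ that sends the fibre to $\zeta$. Let $\psi$ be $\chi$ or $\chi^2$. We show that $\sigma_\psi(V)=0$.

The infinite cyclic cover of $M$ determined by $\varphi$ is again a circle bundle, and $\psi$ is nontrivial on its fibre. By the Serre spectral sequence its homology with coefficients in $\CC_\psi$ vanishes. The same therefore holds for the infinite cyclic cover $\widehat W$ of $W$. A lift of $V$ divides $\widehat W$ into two parts $W_+$ and $W_-$, and the Mayer--Vietoris sequence gives an isomorphism
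\[H_2(V;\CC_\psi)\xrightarrow{\ \cong\ }H_2(W_+;\CC_\psi)\oplus H_2(W_-;\CC_\psi).\]
So $H_2(V;\CC_\psi)$ is the sum of the kernels of the two maps to $H_2(W_\pm;\CC_\psi)$. The intersection form vanishes on each kernel, since $V$ lies in the boundary of the 5-manifold $W_\pm$. A Hermitian form on a space spanned by two isotropic subspaces has signature zero. Hence $\sigma_\psi(V)=0$.

By \eqref{eq:rho} and the hypothesis on $Y$, we now have
\[\rho(Y_0,\chi)=\sigma(V)=\rho(Y_0,\chi^2).\]
If $k\neq0$, then \eqref{eq:lens} gives $p-1=2(p-2)$, which contradicts $p\geq5$. So $k=0$ and $Y_0\cong S^1\times S^2$. Therefore $\sigma(V)=0$, and $\mu(Y,s|_Y)=\mu(Y_0,s|_{Y_0})+\sigma(V)=0$.
\end{proof}

Next we compute the invariants of the hypersurface that will occur in $M_S$. Call a framed knot in a spin 3-manifold \emph{even} if the spin structure on its framed neighbourhood agrees with that of a 0-framed unknot in $S^3$, and \emph{odd} otherwise. A spin structure on $Y$ determines one on $Y(K)$ that agrees with it outside $\nu\eta$. Indeed, a spin structure on $\partial E_K$ extends over $E_K$ exactly when it is the bounding one on the longitude, and the extension is then unique.

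\begin{lemma}\label{lem:compute}
Let $\eta\subseteq S^1\times S^2$ be a framed knot representing $\pm p$ times a generator of $H_1$, and let $Y=(S^1\times S^2)(K)$.
\begin{enumerate}[(i)]
\item If $\chi$ is a character of $H_1(Y)$ with $\chi^p=1$, then $\rho(Y,\chi)=0$.
\item If $\eta$ is odd for a spin structure on $S^1\times S^2$, then the induced spin structure on $Y$ has Rochlin invariant $8\Arf(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_K$ be the result of 0-surgery on $K$. We use a cobordism familiar from knot concordance \cite{COT04}. Glue $(S^1\times S^2)\times I$ to $Y_K\times I$ by identifying $\nu\eta\times\{1\}$ with the surgery solid torus in $Y_K\times\{1\}$, taking the framing curve of $\eta$ to a meridian of $K$. The result is a cobordism $V$ from $(S^1\times S^2)\sqcup Y_K$ to $Y$.

The inclusions of $Y$ and of $S^1\times S^2$ in $V$ induce isomorphisms on $H_1$. So $\chi$ extends over $V$, and $\chi(\eta)=1$. Since $\eta$ generates $H_1(Y_K)\cong\Z$, the extension is trivial on $Y_K$. The first homology of the solid torus injects into that of $Y_K$, with both trivial and twisted coefficients. By the Mayer--Vietoris sequence, $H_2(V;\CC)$ and $H_2(V;\CC_\chi)$ come from $\partial V$. Hence $\sigma(V)=\sigma_\chi(V)=0$, and (i) follows from \eqref{eq:rho}.

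For (ii), give $Y_K$ the spin structure for which the meridian of $K$ is odd. The spin structures then glue to one on $V$, so $\mu(Y)=\mu(S^1\times S^2)+\mu(Y_K)=\mu(Y_K)$. The chosen spin structure on $Y_K$ is the one that does not extend over the trace of the surgery. Its characteristic sublink is $K$, so its Rochlin invariant is $8\Arf(K)$ by \cite[Appendix~C]{KM91}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
\emph{The sphere $T$.} Let $B_1$ and $B_2$ be copies of $S^2\times S^1_t$. Let $O_i\subseteq B_i$ be a small ball centred at $(\text{north pole},0)$ and invariant under the rotations $r_u\times\Id$. Write
\[B=(B_1\sm\Int O_1)\cup_\Omega(B_2\sm\Int O_2),\]
where the gluing along the sphere $\Omega$ matches the circles $\partial O_i\cap(S^2\times\{0\})$. We may assume that the Euler class of $M$ takes the value $p$ on $S^2\times\{\pi\}\subseteq B_1$, and $0$ on $S^2\times\{\pi\}\subseteq B_2$. Let $E_i\subseteq M$ be the preimage of $B_i\sm\Int O_i$. The bundle $E_2$ is trivial, and we write
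\[E_2=S^1\times(B_2\sm\Int O_2),\]
with coordinates $(u,y,t)\in S^1\times S^2\times S^1_t$. Define $T=\{1\}\times\Omega\subseteq\partial E_2$. Its normal bundle is trivial.

The loop $u\mapsto r_u$ is homotopic to one that is constant outside a short arc around $u=1$. Cutting $M$ along $S^1\times\Omega$ and regluing by the corresponding diffeomorphism is the Gluck twist along $T$. Hence
\begin{equation}\label{eq:MT}
M_T\cong E_1\cup_GE_2,
\end{equation}
by a diffeomorphism that is the identity away from $S^1\times\Omega$. The map $G$ extends over $E_2$ as $(u,y,t)\mapsto(u,r_u(y),t)$. So $M_T$ is diffeomorphic to $M$, which proves (i).

\smallskip
\emph{The sphere $S$.} We embed the model $P$ of \eqref{eq:P} in $M$. Let $A\subseteq S^2$ be a thin annulus around the equator, and let $a$ be its northern boundary circle. The two punctured copies of $S^2\times\{0\}$ join to form a sphere $\Sigma\subseteq B$, over which the Euler number is $\pm p$. The circle $a\times\{0\}\subseteq B_2$ divides $\Sigma$ into a southern disc contained in $B_2$ and a second disc $\Delta$, which runs through $B_1$. Thicken $\Delta$ to a 2-handle attached to $A\times S^1_t\subseteq B_2$ along $a\times[-2\varepsilon,2\varepsilon]$, and set
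\[P_0=(A\times S^1_t)\cup(\Delta\times[-2\varepsilon,2\varepsilon])\subseteq B.\]

Choose a section of $M$ over the 2-handle. Over $a\times\{0\}$, its $u$-coordinate has degree $\pm p$, by the value of the Euler number on $\Sigma$. After a homotopy, it extends to a section over $P_0$ that is given on $A\times S^1_t$ by
\[(y,t)\mapsto(c(y),y,t),\]
where $c\colon A\to S^1$ has degree $\pm p$ on the equator. Thickening this section by a short interval in the fibre direction gives an embedding of $P=P_0\times I$ in $M$. Under this embedding, $\nu\eta\times S^1_t$ lies in $\Int E_2$, and is the product of $S^1_t$ with a neighbourhood of the framed knot
\[\eta=\{(c(y),y)\mid y\text{ on the equator}\}\subseteq S^1\times S^2.\]
In particular it is disjoint from $T$. Note that $\eta$ represents $\pm p$ times a generator of $H_1(S^1\times S^2)$.

Let $M'\subseteq M$ be the result of removing an open tubular neighbourhood of the preimage of $S^2\times\{\pi\}\subseteq B_1$. It contains $P\cup T$. Let $K$ be the trefoil, which has $\Arf(K)=1$. Apply Lemma~\ref{lem:knot} with $X=M'$, and define $S=g(T)$. Then $S$ is a smooth sphere with trivial normal bundle, and it is homotopic to $T$ in $M'$.

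\smallskip
\emph{The homeomorphism.} The manifold $M'$ is a circle bundle over a twice punctured $S^2\times S^1$, with Euler number $\pm p$ on the boundary spheres and $0$ on $S^2\times\{\pi\}\subseteq B_2$. So $\pi_1(M')\cong\Z/p\times\Z$. This group is abelian, hence good, and it has no element of order two. By Corollary~\ref{cor:homeo}, $M'_S$ and $M'_T$ are homeomorphic rel.\ boundary. Extending by the identity and using (i), we obtain (ii).

\smallskip
\emph{The obstruction.} The map $g$ extends to a diffeomorphism of pairs $(M(K),T)\to(M,S)$. The Gluck twist along $T$ and the knot surgery take place in disjoint regions, so \eqref{eq:MT} shows that $M_S$ is diffeomorphic to
\[Z=E_1\cup_GE_2(K).\]
The hypersurface $S^1\times S^2\times\{\pi\}\subseteq E_2$ becomes a copy of $Y=(S^1\times S^2)(K)$ in $Z$. It is nonseparating, since it meets the circle $\{1\}\times\{\text{south pole}\}\times S^1_t$ once. By Lemma~\ref{lem:compute}\,(i), it satisfies the hypothesis of Proposition~\ref{prop:obstruction}.

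Let $s$ be a spin structure on $M$. The knot $\eta\times\{0\}$ is a 0-framed unknot in the ball $D^3\times\{0\}\subseteq P$, so it is even for $s$. Hence so is $\eta\times\{\pi\}$. Let $\xi\in H^1(E_2;\Z/2)$ be the nonzero class pulled back from the coordinate $u$. The map $G$ adds one twist to the framing of $S^1\times\{\text{pole}\}$, so it interchanges the two spin structures on $S^1\times\Omega$. These differ by the restriction of $\xi$. Therefore $s|_{E_1}$ and $s|_{E_2}+\xi$ glue to a spin structure on $E_1\cup_GE_2$. Since $p$ is odd we have $\xi(\eta)=1$, so $\eta$ is odd for this spin structure.

Its restriction to the complement of $\nu\eta\times S^1_t$ extends over $E_K\times S^1_t$, giving a spin structure $s'$ on $Z$. By Lemma~\ref{lem:compute}\,(ii),
\[\mu(Y,s'|_Y)=8\Arf(K)=8\neq0\in\Z/16.\]
By Proposition~\ref{prop:obstruction}, $Z\cong M_S$ is not smoothly $h$-cobordant to $M$. This proves (iii).
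\end{proof}

\begin{thebibliography}{HKPR25}

\bibitem[Akb88]{Akb88} S.~Akbulut, \emph{Constructing a fake 4-manifold by Gluck construction to a standard 4-manifold}, Topology \textbf{27} (1988), 239--243.

\bibitem[Akb99]{Akb99} S.~Akbulut, \emph{A fake cusp and a fishtail}, Turkish J. Math. \textbf{23} (1999), 19--31.

\bibitem[APS75]{APS75} M.~F. Atiyah, V.~K. Patodi, and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry.~II}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975), 405--432.

\bibitem[BT25]{BT25} V.~Bais and R.~Torres, \emph{Smooth structures on nonorientable 4-manifolds via twisting operations}, Bull. Lond. Math. Soc. \textbf{57} (2025), 1768--1790.

\bibitem[Cap73]{Cap73} S.~E. Cappell, \emph{Mayer--Vietoris sequences in Hermitian $K$-theory}, Algebraic $K$-theory III, Lecture Notes in Math. 343, Springer, 1973, 478--512.

\bibitem[CG78]{CG78} A.~J. Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part~2, Amer. Math. Soc., 1978, 39--53.

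\bibitem[CH90]{CH90} T.~D. Cochran and N.~Habegger, \emph{On the homotopy theory of simply connected four manifolds}, Topology \textbf{29} (1990), 419--440.

\bibitem[COT04]{COT04} T.~D. Cochran, K.~E. Orr, and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004), 105--123.

\bibitem[CS76]{CS76} S.~E. Cappell and J.~L. Shaneson, \emph{Some new four-manifolds}, Ann. of Math. \textbf{104} (1976), 61--72.

\bibitem[FQ90]{FQ90} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FS81]{FS81} R.~Fintushel and R.~J. Stern, \emph{An exotic free involution on $S^4$}, Ann. of Math. \textbf{113} (1981), 357--365.

\bibitem[FS98]{FS98} R.~Fintushel and R.~J. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem[Gal24]{Gal24} D.~A.~P. Galvin, \emph{The Casson--Sullivan invariant for homeomorphisms of 4-manifolds}, arXiv:2405.07928.

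\bibitem[Glu62]{Glu62} H.~Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem[HKPR25]{HKPR25} J.~Hillman, D.~Kasprowski, M.~Powell, and A.~Ray, \emph{Homotopy classification of 4-manifolds with 3-manifold fundamental group}, arXiv:2508.07504.

\bibitem[KM91]{KM91} R.~Kirby and P.~Melvin, \emph{The 3-manifold invariants of Witten and Reshetikhin--Turaev for $\mathrm{sl}(2,\CC)$}, Invent. Math. \textbf{105} (1991), 473--545.

\bibitem[KM22]{KM22} M.~Klug and M.~Miller, \emph{Concordance of spheres in 4-manifolds with an immersed dual sphere}, arXiv:2211.07177.

\bibitem[KP26]{KP26} A.~Kupers and M.~Powell, \emph{Some remarks on $h$-cobordisms between smooth 4-manifolds}, arXiv:2604.27635.

\bibitem[KPR22]{KPR22} D.~Kasprowski, M.~Powell, and A.~Ray, \emph{Counterexamples in 4-manifold topology}, EMS Surv. Math. Sci. \textbf{9} (2022), 193--249; arXiv:2203.13332.

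\bibitem[KPR23]{KPR23} D.~Kasprowski, M.~Powell, and A.~Ray, \emph{Gluck twists on concordant or homotopic spheres}, Math. Res. Lett. \textbf{30} (2023), 1787--1811; arXiv:2206.14113.

\bibitem[KS77]{KS77} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

\bibitem[KT01]{KT01} R.~C. Kirby and L.~R. Taylor, \emph{A survey of 4-manifolds through the eyes of surgery}, Surveys on surgery theory, Vol.~2, Ann. of Math. Stud. 149, Princeton University Press, 2001, 387--421.

\bibitem[PRT25]{PRT25} M.~Powell, A.~Ray, and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, Selecta Math. (2025); arXiv:2006.05209.

\bibitem[Ran92]{Ran92} A.~A. Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge University Press, 1992.

\bibitem[Sch76]{Sch76} M.~Scharlemann, \emph{Constructing strange manifolds with the dodecahedral space}, Duke Math. J. \textbf{43} (1976), 33--40.

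\bibitem[Sto93]{Sto93} R.~Stong, \emph{Uniqueness of $\pi_1$-negligible embeddings in 4-manifolds: a correction to Theorem~10.5 of Freedman and Quinn}, Topology \textbf{32} (1993), 677--699.

\bibitem[Sto94]{Sto94} R.~Stong, \emph{Uniqueness of connected sum decompositions in dimension 4}, Topology Appl. \textbf{56} (1994), 277--291.

\bibitem[Tor17]{Tor17} R.~Torres, \emph{Smooth structures on nonorientable four-manifolds and free involutions}, J. Knot Theory Ramifications \textbf{26} (2017), 1750085.

\bibitem[Wei99]{Wei99} S.~Weinberger, \emph{Higher $\rho$-invariants}, Tel Aviv Topology Conference: Rothenberg Festschrift, Contemp. Math. 231, Amer. Math. Soc., 1999, 315--320.

\end{thebibliography}
\end{document}
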